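\documentclass[a4paper,12pt]{article}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem*{teo*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
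\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\title{Mumford curves carrying abelian schemes and a converse to the \v{C}erednik--Drinfel'd Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be an odd prime and let $\Gamma\subseteq\PGL_2(\Q_p)$ be a Schottky group of rank at least $2$. We prove that the regular model of its Mumford curve carries a non-isotrivial abelian scheme if and only if $\Gamma$ is arithmetic. Thus, up to commensurability, these curves are exactly the $p$-adic Shimura curves. The proof determines the Dieudonn\'e crystal along each component of the special fibre and shows that the family attains the Arakelov bound. As an application, we prove that the uniformising differential equation of $\Gamma$ is of geometric origin if and only if $\Gamma$ is arithmetic. The corresponding statement for Fuchsian groups is false.
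\end{abstract}

{\small
\textbf{Mathematics Subject Classification (2020)} 11G18, 14G22, 14G35, 14F30.

\textbf{Keywords} Shimura curves, Mumford curves, abelian schemes, arithmetic Schottky groups.}

\section*{Introduction}

By the theorems of \v{C}erednik \cite{Ce} and Drinfel'd \cite{Dr}, a Shimura curve becomes a Mumford curve at a prime where its quaternion algebra ramifies. Such a curve combines two features. Its reduction is totally degenerate, and yet it parametrises abelian varieties, all of which have good reduction. Schottky groups of rank $g$ depend on $3g-3$ parameters, while only countably many conjugacy classes come from quaternion algebras. It is natural to ask whether any other Mumford curve has such a modular interpretation.

The arithmetic groups are by now understood in great detail. Gerritzen and van der Put \cite[Ch.~IX]{GvdP}, and more generally Amor\'os and Milione \cite{AM}, give generators and fundamental domains for quaternionic Schottky groups of rank $(p+1)/2$. Andr\'e \cite{An} studies the differential equations satisfied by $p$-adic uniformisations, which for Shimura curves are of Gauss--Manin type.

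The converse question has mostly been studied over $\CC$. D.~and G.~Chudnovsky \cite{CC} predicted that the uniformising equation of a Fuchsian group is globally nilpotent only for arithmetic groups and subgroups of triangle groups. Bouw and M\"oller \cite{BM} disproved this with equations of geometric origin attached to Teichm\"uller curves. On the $p$-adic side, Kato \cite{Ka} found non-arithmetic triangle groups over extensions of $\Q_2$, $\Q_3$ and $\Q_5$, and their equations are hypergeometric.

In this paper we show that over $\Q_p$, for $p$ odd, there are no exceptions at all. Let $K$ be the completed maximal unramified extension of $\Q_p$ and $W$ its ring of integers. Our main result (Theorem \ref{main}) contains the following statement.

\begin{teo*}
Let $p$ be an odd prime and $\Gamma\subseteq\PGL_2(\Q_p)$ a Schottky group of rank $g\geq2$. Let $X$ be its Mumford curve and $\cX$ the minimal regular model of $X$ over $W$. The following conditions are equivalent.
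\begin{enumerate}[$(a)$]
\item The group $\Gamma$ is arithmetic: up to conjugation, it is commensurable with the group of $\fp$-units of a totally definite quaternion algebra over a totally real field $F$ with $F_\fp=\Q_p$.
\item The model $\cX$ carries a non-isotrivial abelian scheme.
\item The curve $X_{\Kb}$ carries a non-isotrivial abelian scheme whose $\ell$-adic monodromy factors through the profinite completion of $\Gamma$, for some prime $\ell\neq p$.
\item The uniformising differential equation of $\Gamma$ is of geometric origin.
\end{enumerate}
\end{teo*}

That $(a)$ implies the other conditions is essentially the \v{C}erednik--Drinfel'd Theorem, and the converse implications are the new content. Condition $(b)$ places no restriction on the dimension or the endomorphisms of the abelian scheme. We do not assume that $\Gamma$ is cocompact, that its traces are algebraic, or that $X$ is defined over a number field. All of this follows. The same method explains the genus of the curves in \cite{GvdP} and \cite{AM} (Corollary \ref{genus}).

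\begin{teo*}
Let $p$ be odd and let $X$ be any Mumford curve over $K$, of genus $g\geq2$, whose minimal regular model carries a non-isotrivial abelian scheme. Then $g\geq(p+1)/2$. If equality holds, its Schottky group is arithmetic and acts simply transitively on the vertices of the Bruhat--Tits tree of $\PGL_2(\Q_p)$.
\end{teo*}

Our starting point is that non-isotrivial abelian schemes over $\PP^1$ exist in characteristic $p$, by Moret-Bailly \cite{MB}, but do not lift. R\"ossler and Schr\"oer \cite{RS} study this for the total spaces of these families, and Cheng \cite{Ch} proves non-liftability modulo $p^2$ for families with small $\ell$-adic monodromy over smooth proper curves. On a semistable curve, each node allows one simple pole in the lift of the Hodge filtration. We show that $p+1$ poles are needed, and that exactly $p+1$ poles determine the shape of the family. This yields equality in the Arakelov inequality, so that the theorem of Viehweg and Zuo \cite{ViZ} applies.

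Section \ref{S1} collects what we need on Mumford curves and Shimura curves. Section \ref{S2} contains the crystalline analysis, which is the core of the paper. In section \ref{S3} we prove that $(b)$ implies $(a)$, and in section \ref{S4} we prove the remaining implications. Section \ref{S5} gives the genus bound and some examples.

\subsection*{Notation}
The prime $p$ is always odd. We put $k=\overline{\mathbb{F}}_p$, $W=W(k)$ and $K=W[1/p]$. We write $\Kb$ for an algebraic closure of $K$, $G_K$ for its Galois group and $\CC_p$ for its completion, with $v(p)=1$. We fix an isomorphism $\Kb\simeq\CC$ and use it to view varieties over $\Kb$ as complex varieties. The complex upper half-plane is $\mathfrak h$, and the Drinfel'd half-plane of a finite extension $L$ of $\Q_p$ is $\Omega_L$. Analytic spaces are Berkovich spaces.

An abelian scheme over a proper curve in characteristic $0$ is \emph{non-isotrivial} if its moduli map is not constant. Equivalently, its Hodge bundle has positive degree, or its monodromy is not unitary. For a curve over $W$ the term refers to the generic fibre.

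\section{Mumford curves and Shimura curves}\label{S1}

\subsection{Schottky groups and regular models}

We refer to \cite{Mu} and \cite{GvdP} for this subsection. Let $\Gamma\subseteq\PGL_2(K)$ be a Schottky group of rank $g\geq2$, with domain of discontinuity $\Omega_\Gamma$ and Mumford curve $X=X_\Gamma$. Let $\cT_\Gamma$ be the smallest $\Gamma$-stable subtree of the Bruhat--Tits tree of $\PGL_2(K)$. It is locally finite and has no leaves, and its edges have length $1$.

The tree $\cT_\Gamma$ is the dual graph of a regular formal model $\cY$ of $\Omega_\Gamma$. Each component $C$ of the special fibre $Y$ is a projective line. We write $S_C$ for its set of nodes, $r_C=\#S_C$ and $C^\circ=C\smallsetminus S_C$. Contracting the other components gives a morphism from $\cY$ to a formal projective line $P_C$ over $W$, which is an isomorphism along $C^\circ$. Near a node $C\cap C'$ the model is given by
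\[
xy=p,\qquad C=\{y=0\},\qquad C'=\{x=0\},
\]
where $x$ is a coordinate on $P_C$. The quotient $\Gamma\backslash\cY$ is the completion of the minimal regular model $\cX$ of $X$, and
\begin{equation}\label{euler}
2g-2=\sum_{C\bmod\Gamma}(r_C-2).
\end{equation}
We will work under the hypothesis
\[
\text{(V)}\qquad r_C\leq p+1\ \text{ for every component } C.
\]
It holds whenever $\Gamma\subseteq\PGL_2(\Q_p)$.

A \emph{Mumford cover} of $X$ is a morphism $X_{\Gamma'}\to X_\Gamma$ with $\Gamma'$ of finite index in $\Gamma$. Since $\PP^1_k$ is simply connected, Mumford covers are exactly the generic fibres of the connected finite \'etale covers of $\cX$. They define a surjection $\pi_1(X)\to\widehat\Gamma\times G_K$. An $\ell$-adic local system is \emph{of Schottky type} if its geometric monodromy factors through $\widehat\Gamma$.

\begin{defn}
Lift the free group $\Gamma$ to $\mathrm{SL}_2(\Kb)$. The trivial connection on $\cO^2$ over $\Omega_\Gamma$ descends to a connection $V_\Gamma$ on $X_{\Kb}$, called the \emph{uniformising differential equation}. It is \emph{of geometric origin} if, over some dense open subset of $X_{\Kb}$, it is a subquotient of the Gauss--Manin connection of a smooth projective family.
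\end{defn}

Geometric origin can be checked on a finite \'etale cover, so it does not depend on the lift. The line bundle $\mathcal L\subseteq V_\Gamma$ spanned by $(z,1)$ has degree $g-1>0$. A horizontal line subbundle would have degree $0$ and would therefore have to contain $\mathcal L$, which is impossible. Hence $V_\Gamma$ is irreducible. Its complex monodromy is not unitary, because the bundle is not semistable.

\begin{defn}\label{arith}
Let $F$ be a totally real field, $\fp$ a prime of $F$ with $F_\fp=\Q_p$, and $\overline B$ a totally definite quaternion algebra over $F$ which splits at $\fp$. We call $\Gamma$ \emph{arithmetic} if, for some such data, a conjugate of $\Gamma$ in $\PGL_2(\CC_p)$ is commensurable with the image of $\cO_{\overline B}[1/\fp]^\times$ in $\PGL_2(\Q_p)$.
\end{defn}

\subsection{The \v{C}erednik--Drinfel'd Theorem}

Let $F\subseteq\R$ be a totally real field, and let $\fp$ be the prime induced by $F\subseteq\CC\simeq\Kb$. Let $B$ be a quaternion division algebra over $F$ which splits at the given real place and at no other, and let $\cO_B$ be a maximal order. Consider open subgroups $U\subseteq\widehat{\cO}_B^\times$ which are maximal at all primes above $p$. We call $U$ \emph{small} if it lies in $\widehat{\cO}_F^\times(1+m\widehat{\cO}_B)$ for a sufficiently divisible integer $m$ prime to $p$. Let $G_U$ be the image of $B_+^\times\cap U$ in $\mathrm{PSL}_2(\R)$. For small $U$ the Shimura curve $S_U=G_U\backslash\mathfrak h$ has genus at least $2$. We view it as a curve over $\Kb$.

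\begin{teo}\label{CD}
Let $U$ be small.
\begin{enumerate}[$(i)$]
\item \emph{(\cite{Ca})} If $B$ splits at $\fp$, the Jacobian of $S_U$ has good reduction.
\item \emph{(\cite{Ce}, \cite{Dr}, \cite{Va})} Suppose that $B$ ramifies at $\fp$, and let $\overline B$ be obtained by interchanging the invariants at $\fp$ and at the split real place. Then $S_U\simeq\Delta_U\backslash\Omega_{F_\fp}$ for a Schottky group $\Delta_U$ commensurable with the image of $\cO_{\overline B}[1/\fp]^\times$. These isomorphisms are Hecke-equivariant away from $p$. In particular, a morphism $S_{U'}\to S_U$ induced by an element of $B_+^\times\cap(\cO_B\otimes\Z_p)^\times$ is a Mumford cover.\qed
\end{enumerate}
\end{teo}

The next lemma will allow us to recognise Mumford covers. For the basic properties of finite morphisms of analytic curves see \cite{ABBR}.

\begin{lemma}\label{maps}
Assume \emph{(V)}. Let $L$ be a finite extension of $\Q_p$, let $\Delta\subseteq\PGL_2(L)$ be a cocompact Schottky group, and let $f:X\to S=\Delta\backslash\Omega_L$ be a non-constant morphism over $\CC_p$. Then $L=\Q_p$, and $\Gamma$ is conjugate to a subgroup of finite index of $\Delta$.
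\end{lemma}

\begin{proof}
Let $q$ be the residue cardinality of $L$ and $e$ its ramification index. The skeleton $\Sigma_S$ is a $(q+1)$-regular graph with edges of length $1/e$. The complement of $\Sigma_X=\Gamma\backslash\cT_\Gamma$ in $X$ is a union of open discs. On such a disc $f$ lifts to $\Omega_L$. The image is a disc containing no point of $\PP^1(L)$, so it misses the tree of $L$. Hence $f^{-1}(\Sigma_S)\subseteq\Sigma_X$.

Let $\xi$ lie above a vertex of $\Sigma_S$. The tangent map at $\xi$ is a rational function on $\PP^1_k$, of separable degree $n$ say. By the Riemann--Hurwitz formula, the $q+1$ directions of $\Sigma_S$ have at least $n(q-1)+2$ preimages. These are all directions of $\Sigma_X$. So (V) gives $n=1$ and $q=p$, and $\xi$ is a vertex of valence $p+1$.

An edge starting at $f(\xi)$ lifts to a path in $\Sigma_X$ starting at $\xi$. This path ends at a vertex, so its length is at least $1$. Its length is also at most $1/e$, because $f$ has positive integral slopes. Thus $e=1$ and the slopes equal $1$, so that $f$ has local degree $1$ at $\xi$. By connectedness, $\Sigma_X\to\Sigma_S$ is a covering of graphs of degree $\deg f$. Hence $f$ lifts to an isomorphism from $X$ onto a Mumford cover of $S$. Finally, a Mumford curve determines its Schottky group up to conjugation.
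\end{proof}

\section{Abelian schemes over trees of projective lines}\label{S2}

In this section we assume (V) and fix an abelian scheme $\cA$ over $\cX$ of relative dimension $d$. Let $(\cH,\nabla)$ be its first de Rham cohomology and $\cF\subseteq\cH$ its Hodge bundle. We use the same letters for their pull-backs to $\cY$. Their restrictions to $Y$ are denoted by $H$ and $\omega$, and we put $Q=H/\omega$. On a component $C$ we have the Kodaira--Spencer map $\theta_C:\omega_C\to Q_C\otimes\Omega^1_C$.

\subsection{The Dieudonn\'e crystal near a node}

Fix a component $C$ and write $P=P_C$. The contravariant Dieudonn\'e crystal \cite{BBM} of $\cA_Y$ takes the value $\cH$ on $\cY$. Its value on the thickening $C\subseteq P$ is a vector bundle with connection $\cD$ lifting $H_C$, which we algebraise to $\PP^1_W$. Along $C^\circ$ there is a canonical horizontal isomorphism $\cH\simeq\cD$.

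\begin{lemma}\label{taylor}
Let $a=C\cap C'$ be a node and let $n$ be a section of $\cH$ near $a$. There are sections $n_0,n_1$ of $\cD$ near $a$ such that, along $C^\circ$,
\[
n\equiv n_0+\frac{p}{x}\,n_1\pmod{p^2\cD}.
\]
Moreover $n_0|_C=n|_C$ and $n_1(a)=\bigl(\nabla_{\partial/\partial y}(n|_{C'})\bigr)(a)$.
\end{lemma}

\begin{proof}
Let $2C\subseteq\cY$ be the subscheme given near $a$ by $y^2=0$. Give the ideal $(y)$ the trivial divided powers. They are compatible with those of $(p)$, because $p^j/j!\equiv0\pmod{p^2}$ for $j\geq2$ and $p$ odd. So $2C$ is a divided power thickening of $C$ which maps both to $\cY$ and to $P$. The crystal identifies the pull-backs of $\cH$ and $\cD$ to $2C$. As $\cO_{2C}$ is generated over $\cO_P$ by $1$ and $y$, we can write $n=n_0+yn_1$ on $2C$. This gives the congruence and the formula for $n_0|_C$.

Now restrict to $x=0$, which is the first order neighbourhood $\mathrm{Spec}\,k[y]/(y^2)$ of $a$ in $C'$. This scheme maps to the point $a$ of $P$. Our identification therefore becomes the trivialisation of $H_{C'}$ to first order given by its connection. In this trivialisation $n|_{C'}=n_0(a)+yn_1(a)$.
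\end{proof}

Let $\cM\subseteq\cD$ be the inverse image of $\omega_C$, and put $M=\cM/p\cM$. There is an exact sequence
\begin{equation}\label{seqM}
0\longrightarrow Q_C\stackrel{p}{\longrightarrow}M\longrightarrow\omega_C\longrightarrow0.
\end{equation}
Along $C^\circ$ the inclusion $\cF\subseteq\cM$ splits this sequence. By Lemma \ref{taylor} the splitting has at most simple poles, so it defines an injection
\begin{equation}\label{split}
\sigma:\omega_C(-S_C)\longrightarrow M.
\end{equation}
Choose homogeneous coordinates $z_0,z_1$ on $P$, and let $\varphi$ be the lift of the absolute Frobenius $\Fr$ with $\varphi(z_i)=z_i^p$. Verschiebung $\cD\to\varphi^*\cD$ has cokernel killed by $p$, and its image modulo $p$ is $\Fr^*\omega_C$. Hence it induces isomorphisms
\begin{equation}\label{frob}
\cD\simeq\varphi^*\cM,\qquad H_C\simeq\Fr^*M.
\end{equation}
Every connection on $\PP^1_K$ is trivial. So $\cD_K=\cM_K$ is a trivial bundle, and its global sections are horizontal. In particular the $F$-isocrystal of $\cA_C$ is constant, and the $p$-rank is constant along $C$.

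\subsection{The structure along a component}

\begin{prop}\label{structure}
There is an integer $s=s_C\geq0$ with the following properties. Put $u=2d-2s$, $\Lambda=W^u\oplus W^{2s}$ and $\Lambda'=W^u\oplus pW^{2s}$.
\begin{enumerate}[$(a)$]
\item The bundle $\cD$ is isomorphic to the kernel of
\[
\Lambda\otimes\cO_P\longrightarrow(\Lambda/\Lambda')\otimes\cO_C=(\cO_C^2)^s\xrightarrow{\ (z_0^p,\,z_1^p)\ }\cO_C(p)^s,
\]
and the elements of $\Lambda$ are horizontal.
\item The images $H_C^+\subseteq H_C^{\geq0}$ of $p\Lambda\otimes\cO_P$ and $\Lambda'\otimes\cO_P$ in $H_C$ are horizontal subbundles. The graded pieces of this filtration are $\cO(p)^s$, $\cO^u$ and $\cO(-p)^s$. Moreover $H_C^+\subseteq\omega_C\subseteq H_C^{\geq0}$.
\item We have $\omega_C\simeq\cO(p)^s\oplus\cO^{d-2s}\oplus\cO(-1)^s$. The map $\theta_C$ vanishes on the sum $\omega_C^{\geq0}$ of the first two summands.
\end{enumerate}
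\end{prop}

\begin{proof}
We first bound the degrees of the line bundle summands of $M$. Let $M^{\rm top}=\cO(m)^t$ be the part of largest degree, and suppose that $m\geq2$. By \eqref{frob}, the corresponding part of $H_C$ is $H^{\rm top}=\cO(pm)^t$. It has no non-zero map to $Q_C\subseteq M$, so it lies in $\omega_C$. Then \eqref{split} gives $pm-r_C\leq m$. By (V), this forces $p=3$, $m=2$ and $r_C=4$.

In this remaining case $\sigma$ maps $H^{\rm top}(-S_C)$ isomorphically onto $M^{\rm top}$. Verschiebung on $H_C$ is the composite $H_C\simeq\Fr^*M\to\Fr^*\omega_C$, so it maps $H^{\rm top}$ onto $\Fr^*(H^{\rm top}(-S_C))$. Its stable rank on $H^{\rm top}$ thus drops from $t$ to $0$ at the nodes. Its stable rank on $H_C/H^{\rm top}$ cannot increase under specialisation. This contradicts the constancy of the $p$-rank.

Hence the degrees in $H_C$ are at most $p$. The same argument for the dual abelian scheme shows that they are at least $-p$. As $\deg M=0$, we obtain
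\[
M\simeq\cO(1)^s\oplus\cO^u\oplus\cO(-1)^s.
\]

$(a)$ Since $H^1(M)=H^1(M^\vee)=0$, the summand $\cO^u$ lifts to a summand of $\cM$. Since $H^1(M(1))=0$, the subbundle $\cO(-1)^s$ lifts to a subbundle of a complement, and the quotient is $\cO(1)^s$. The class of this extension is a square matrix over $H^1(P,\cO(-2))=W$. It vanishes modulo $p$, and it is invertible over $K$ because $\cM_K$ is trivial. By the theory of elementary divisors,
\[
\cM\simeq\cO^u\oplus\bigoplus_{j=1}^s\cE_{e_j},\qquad
\cE_e=\ker\Bigl(\cO_P^2\xrightarrow{(z_0,z_1)}\cO_P(1)/p^e\Bigr),\qquad e_j\geq1.
\]
By \eqref{frob}, $\cD$ is the sum of $\cO^u$ and the $\varphi^*\cE_{e_j}$. In this description constant vectors are horizontal, since they are global sections of $\cD_K$. Put $z=z_1/z_0$. The section $(z^p,-1)$ of $\varphi^*\cE_e$ has derivative $(pz^{p-1},0)$, which lies in $\varphi^*\cE_e$ only if $e=1$. As $\cD$ is stable under the connection, every $e_j$ equals $1$.

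$(b)$ The first two assertions follow from $(a)$. By \eqref{seqM}, the degrees in $Q_C$ are at most $1$ and those in $\omega_C$ are at least $-1$. So the maps $H_C^+\to Q_C$ and $\omega_C\to H_C/H_C^{\geq0}$ vanish.

$(c)$ The bundles $\cM(-1)$ and $\cD(-1)$ have no global sections. Their first cohomology groups have lengths $s$ and $ps$, since
\[
H^1(\cE_1(-1))=H^0(\cO_C),\qquad H^1((\varphi^*\cE_1)(-1))=H^0(\cO_C(p-1)).
\]
From $\cD/\cM=Q_C$ we get $\deg Q_C=\chi(Q_C(-1))=s-ps$. Therefore $\omega_C/H_C^+$ has degree $-s$. It is a subbundle of $\cO^u$ and a quotient of $M$, so it is isomorphic to $\cO^{d-2s}\oplus\cO(-1)^s$. The extension of this bundle by $\cO(p)^s$ splits. Finally, $\omega_C^{\geq0}$ is the inverse image in $H_C^{\geq0}$ of a constant subspace of $\cO^u$. Hence it is horizontal, and $\theta_C$ vanishes on it.
\end{proof}

\begin{prop}\label{nodes}
Suppose that $s_C>0$ for some component. Then $r_C=p+1$ for every $C$, and $s=s_C$ does not depend on $C$. At every node $a=C\cap C'$ we have
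\begin{equation}\label{transv}
\omega_a=H^+_{C,a}\oplus\omega^{\geq0}_{C',a}.
\end{equation}
\end{prop}

\begin{proof}
Let $s_C>0$. A local section $w$ of $H_C^+$ over $C^\circ$ lifts to a section $\tilde w$ of $\cF$. This lift lies in $p\Lambda\otimes\cO_P$, and it is unique modulo $p\cF\subseteq p\Lambda'\otimes\cO_P$. So $w\mapsto\tilde w/p$ defines, over $C^\circ$, a section $\tau$ of the surjection
\[
(z_0^p,z_1^p):(\Lambda/\Lambda')\otimes\cO_C=(\cO_C^2)^{s_C}\longrightarrow\cO_C(p)^{s_C}=H_C^+.
\]
The kernel of this surjection is $H_C/H_C^{\geq0}$, which is a quotient of $Q_C$. By Lemma \ref{taylor}, $\tau$ has at most a simple pole at $a=C\cap C'$. Its residue sends $w\in H^+_{C,a}$ to the class of $\theta_{C'}(w)(\partial/\partial y)$ in this kernel.

Let $\delta$ be the square-free binary form of degree $r_C$ vanishing on $S_C$. Then $\tau=(\alpha,\beta)/\delta$, where $\alpha$ and $\beta$ are square matrices of forms of degree $r_C-p$ satisfying
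\[
z_0^p\,\alpha+z_1^p\,\beta=\delta\cdot\mathrm{Id}.
\]
This is impossible if $r_C<p$. If $r_C=p$, it makes $\delta$ a $p$-th power. Thus $r_C=p+1$. The forms $z_0^p$ and $z_1^p$ have no linear syzygy, so $\alpha$ and $\beta$ are scalar matrices. They have no common zero, since otherwise $\delta$ would be a linear form times a $p$-th power. Hence the residue of $\tau$ at every node is injective.

It follows that $\theta_{C'}$ is injective on $H^+_{C,a}$. It vanishes on $\omega^{\geq0}_{C',a}$, which has codimension $s_{C'}$ in $\omega_a$. So these two subspaces meet trivially, and $s_{C'}\geq s_C>0$. By symmetry $s_{C'}=s_C$, which gives \eqref{transv}. We conclude because $Y$ is connected.
\end{proof}

\subsection{Horizontal sections}

Modulo $p$, the family has now been separated into a moving part of dimension $2s$ and a remainder of dimension $d-2s$. We must show that the remainder does not move in characteristic $0$ either. In the next two lemmas we assume that $s>0$.

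\begin{lemma}\label{sections}
The bundle $\cF$ has $d-2s$ global sections on $\cY$ which are everywhere linearly independent.
\end{lemma}

\begin{proof}
By \eqref{transv}, at a node $a=C\cap C'$ the space $\omega^0_a=\omega^{\geq0}_{C,a}\cap\omega^{\geq0}_{C',a}$ is a complement of $H^+_{C,a}$ in $\omega^{\geq0}_{C,a}$, and
\[
\omega_a=H^+_{C,a}\oplus H^+_{C',a}\oplus\omega_a^0.
\]
The complements of $H_C^+$ in $\omega_C^{\geq0}$ are the graphs of the maps $\cO^{d-2s}\to\cO(p)^s$. Evaluation of sections of $\cO(p)$ at $p+1$ points is bijective. So exactly one complement has fibre $\omega_a^0$ at every $a\in S_C$. These complements glue to a subbundle $\omega^0\subseteq\omega$. It is trivial on each component and $Y$ is a tree, so $\omega^0$ is trivial and $H^1(Y,\omega^0)=0$.

The quotient $\bar\omega=\omega/\omega^0$ restricts to $\cO(p)^s\oplus\cO(-1)^s$ on each component, and $\bar\omega_a=H^+_{C,a}\oplus H^+_{C',a}$. By the same bijectivity, the difference map $\prod_CH^0(C,\bar\omega)\to\prod_a\bar\omega_a$ is an isomorphism. Since $H^1(C,\bar\omega)=0$, we get $H^1(Y,\bar\omega)=0$, and hence $H^1(Y,\omega)=0$. A basis of $\omega^0$ therefore lifts successively to $\cF/p^j\cF$ for all $j$.
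\end{proof}

\begin{lemma}\label{liouville}
Every global section of $\cH$ on $\cY$ is horizontal.
\end{lemma}

\begin{proof}
Suppose that $\nabla h\neq0$. Write $\nabla h=p^j\eta$, where $\eta$ is a section of $\cH$ tensored with the dualising sheaf of $\cY$ and is not divisible by $p$. Fix a component $C$, and express $\eta$ along $C^\circ$ in the standard basis of $\Lambda'$. This basis is horizontal, so the coordinates of $\eta$ are exact forms. In particular their Laurent expansions at the nodes have zero residue.

The reduction $\eta|_C$ is a section of $H_C\otimes\Omega^1_C(S_C)=H_C(p-1)$. As $\cO(-1)$ has no sections, it takes values in $H_C^{\geq0}$. Hence the coordinates of $\eta$ are integral. The reductions of the first $u$ coordinates give the image of $\eta|_C$ in $\cO^u\otimes\Omega^1_C(S_C)$. These are forms on $\PP^1_k$ with at most simple poles and zero residues, so they vanish. We have shown that $\eta|_C$ takes values in $H_C^+$ for every $C$.

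Near a node $a=C\cap C'$ write $\eta=n\,dx/x$, and apply Lemma \ref{taylor} to $n$. Then $n_0\in\Lambda'\otimes\cO_P$. Since $n|_{C'}$ is a section of the horizontal subbundle $H^+_{C'}$, we have
\[
n_1(a)\in H^+_{C',a}\subseteq\omega_a\subseteq H^{\geq0}_{C,a}.
\]
This means that $n_1\in\Lambda'\otimes\cO_P+x\cD$. Recall that $p\cD\subseteq\Lambda'\otimes\cO_P$. Modulo $p\Lambda'$, the term $(p/x)n_1$ is therefore regular at $a$, and the error term in $p^2\cD$ vanishes.

So modulo $p$ all the coordinates of $\eta$ have at most simple poles. Their residues are zero, so they vanish. Thus $\eta$ is divisible by $p$ along every $C^\circ$. Since $Y$ is reduced, $\eta$ is divisible by $p$, which is a contradiction.
\end{proof}

For an abelian scheme over a curve in characteristic $0$, we denote by $\cN$ the largest $\nabla$-stable subbundle of the Hodge bundle. It is obtained by taking kernels of $\cO$-linear maps finitely many times. So its formation commutes with extension of scalars, analytification and \'etale pull-back.

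\begin{teo}\label{local}
Assume \emph{(V)}, and let $\cA$ be a non-isotrivial abelian scheme over $\cX$ of relative dimension $d$. Then $\cT_\Gamma$ is $(p+1)$-regular, and there is an integer $s\geq1$ such that, on $X$,
\[
\deg\cF=s(2g-2),\qquad\mathrm{rank}\,\cN\geq d-2s.
\]
\end{teo}

\begin{proof}
By Proposition \ref{structure}, $\deg\cF=(p-1)\sum_{C\bmod\Gamma}s_C$. This degree is positive, so Proposition \ref{nodes} applies, and \eqref{euler} gives the first formula. The second follows from Lemmas \ref{sections} and \ref{liouville}.
\end{proof}

\section{From abelian schemes to Shimura curves}\label{S3}

In this section we combine Theorem \ref{local} with the complex uniformisation of $X$.

\begin{teo}\label{ba}
Assume \emph{(V)}. If $\cX$ carries a non-isotrivial abelian scheme $\cA$, then $\Gamma$ is arithmetic.
\end{teo}

\begin{proof}
Write $X(\CC)=G\backslash\mathfrak h$, and let $\mu$ be the monodromy representation of $G$ on the first integral cohomology of a fibre of $\cA$.

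\smallskip
\emph{Step 1: the Arakelov equality.} The polarisation is definite on $\cN$, so $\cN\oplus\overline{\cN}$ is a unitary subvariation of Hodge structures. By Theorem \ref{local}, the Hodge bundle of its orthogonal complement has rank $d_0\leq2s$ and degree $s(2g-2)$. The Arakelov inequality bounds this degree by $d_0(g-1)$. So equality holds. By \cite[Propositions 1.2 and 1.4]{ViZ}, a variation attaining this bound is the tensor product of a unitary local system and the uniformising variation of rank $2$. Thus
\[
\mu\otimes\CC\simeq(\lambda\otimes t)\oplus t',
\]
where $t\neq0$ and $t'$ are unitary, and $\lambda:G\to\mathrm{SL}_2(\R)$ lifts the inclusion $G\subseteq\mathrm{PSL}_2(\R)$.

\smallskip
\emph{Step 2: the group $G$ is arithmetic.} The representation $\End(\mu)\otimes\CC$ is a sum of representations $\Sym^j\lambda\otimes t''$, with $0\leq j\leq2$ and $t''$ irreducible unitary. These are irreducible by Schur's lemma, because $\Sym^i\lambda$ is irreducible and unbounded for $i>0$. One of them is $\Sym^2\lambda$.

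Since $\End(\mu)$ is defined over $\Z$, the traces of $\Sym^2\lambda$ are algebraic integers and generate a number field $F\subseteq\R$. Moreover each Galois conjugate of $\Sym^2\lambda$ is again a constituent. Having dimension $3$, such a conjugate is either unitary or of the form $\Sym^2\lambda\otimes\chi$ for a character $\chi$. In the second case $\chi^2=\chi^3=1$, since the conjugate is self-dual with trivial determinant, and so $\chi=1$.

Hence the numbers $(\mathrm{tr}\,\lambda(\gamma))^2$ are algebraic integers generating $F$, and they are bounded under every embedding of $F$ other than the identity. This is Takeuchi's criterion \cite{Ta}. It shows that $F$ is totally real and that $G$ is an arithmetic subgroup of $B_+^\times/F^\times$, for an algebra $B$ as in Theorem \ref{CD}.

\smallskip
\emph{Step 3: a Mumford cover of $X$ maps to a Shimura curve.} For $n$ prime to $p$, let $G(n)$ be the kernel of $\mu$ modulo $n$. Since $\cA[n]$ is finite \'etale over $\cX$, the curve $G(n)\backslash\mathfrak h$ is a Mumford cover of $X$.

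Consider the rational representation of $G$ on the pure quaternions of $B$. Its complexification is the sum of the distinct Galois conjugates of $\Sym^2\lambda$, so it embeds in $\End(\mu)\otimes\Q$. Given finitely many primes $\mathfrak l\nmid p$ of $F$, we can therefore choose $n$ so that $G(n)$ lies in any prescribed neighbourhood of $1$ in each $B_{\mathfrak l}^\times/F_{\mathfrak l}^\times$.

The reduced norm maps $G$ onto a finite subgroup of $F^\times/F^{\times2}$. Each non-trivial class in it is a non-square at some prime $\mathfrak l\nmid p$. So for suitable $n$ the group $G(n)$ is represented by elements of norm $1$. They have integral traces, and hence lie in a maximal order $\cO_B$. Given $m$ prime to $p$, we enlarge $n$ so that they are congruent to scalars modulo $m$. Then $G(n)\subseteq G_U$ for a small $U$. We obtain a non-constant morphism $X_{\Gamma'}\to S_U$, where $\Gamma'$ has finite index in $\Gamma$.

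\smallskip
\emph{Step 4: conclusion.} Up to isogeny, the Jacobian of $S_U$ is a factor of that of $X_{\Gamma'}$, so it has toric reduction. By Theorem \ref{CD}, the algebra $B$ ramifies at $\fp$ and $S_U\simeq\Delta_U\backslash\Omega_{F_\fp}$. The group $\Gamma'$ has the same tree as $\Gamma$. Lemma \ref{maps} now shows that $F_\fp=\Q_p$ and that $\Gamma'$ is conjugate to a subgroup of finite index of $\Delta_U$.
\end{proof}

\section{Application to uniformising differential equations}\label{S4}

The arguments of section \ref{S2} depend on the base ring $W$ being unramified. In this section we produce abelian schemes over $\cX$ from data given only over $\Kb$. Hypothesis (V) is not needed until Theorem \ref{main}.

\subsection{Local systems of weight one}

The following construction with an auxiliary imaginary quadratic field is of a well-known kind (cf.\ \cite{CS}). Fix $\sqrt{-1}\in K$. Let $A$ be an abelian scheme over $X_{\Kb}$ on which $\Q(i)$ acts up to isogeny. We call $A$ \emph{normalised} if $i$ acts on $\cN$ as multiplication by $\sqrt{-1}$. Since $\sqrt{-1}\in K$, this condition is preserved by conjugation under $G_K$.

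We use a theorem of Deligne \cite[1.13]{De3}. A polarised variation of Hodge structures is a sum $\bigoplus V_j\otimes W_j$, where the $V_j$ are distinct irreducible local systems carrying polarised complex variations, and the $W_j$ are constant complex Hodge structures. The variation on $V_j$ is unique up to a shift. It has a single Hodge type if and only if $V_j$ is unitary.

\begin{lemma}\label{hodge}
\begin{enumerate}[$(i)$]
\item If $A$ is normalised, every $\Q(i)$-linear endomorphism of the local system $H^1(A,\Q)$ comes from $\End(A)\otimes\Q$.
\item Let $\VV$ be a semisimple rational local system on $X(\CC)$ which contains a lattice. Suppose that each complex constituent of $\VV$ is unitary or underlies a polarised variation with types $(1,0)$ and $(0,1)$. Then $\VV\otimes\Q(i)\simeq H^1(A,\Q)$ for a normalised abelian scheme $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Abelian schemes correspond to polarisable integral variations with types $(1,0)$ and $(0,1)$ \cite[4.4.3]{De1}.

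$(i)$ If $V_j$ is not unitary, then $W_j$ has a single Hodge type, so every flat endomorphism preserves the Hodge decomposition of $V_j\otimes W_j$. The unitary part is $\cN\oplus\overline{\cN}$, and its Hodge decomposition is given by the eigenspaces of $i$.

$(ii)$ Give the non-unitary constituents of $\VV\otimes\Q(i)\otimes\CC$ their unique variations with types $(1,0)$ and $(0,1)$. On the unitary part, let the $(1,0)$-part be the $\sqrt{-1}$-eigenspace of $i$. By uniqueness, this decomposition is compatible with complex conjugation. It is polarisable over $\CC$, and averaging gives a real $i$-invariant polarisation.

Every flat $i$-invariant alternating form makes the $(1,0)$-part isotropic. On the non-unitary part this follows from uniqueness, on the unitary part it follows from $i$-invariance, and the two parts are orthogonal. These forms constitute a vector space defined over $\Q$, and positivity is an open condition. So there is a rational polarisation.
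\end{proof}

\subsection{Descent to the regular model}

\begin{prop}\label{cb}
Suppose that $X_{\Kb}$ carries a non-isotrivial abelian scheme whose $\ell$-adic Tate module is of Schottky type, for some $\ell\neq p$. Then $\cX$ carries a non-isotrivial abelian scheme.
\end{prop}

\begin{proof}
Applying Lemma \ref{hodge} $(ii)$ to its first cohomology, we may assume that the abelian scheme is normalised. It is defined, together with its $\Q(i)$-action, over a finite extension of $K$. Let $A$ be its Weil restriction to $X$. Then $A_{\Kb}$ is non-isotrivial and normalised, and $V_\ell A$ is a representation of $\widehat\Gamma\times G_K$.

Let $\mathfrak E$ be the commutant of $\Q(i)$ in $\End(A_{\Kb})\otimes\Q$. By Lemma \ref{hodge} $(i)$, the semisimple algebra $\mathfrak E\otimes\Q_\ell$ is the commutant of $\widehat\Gamma$ and $\Q(i)$ on $V_\ell A$. So the factor $G_K$ acts through a homomorphism
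\[
\chi:G_K\longrightarrow(\mathfrak E\otimes\Q_\ell)^\times,
\]
and the Galois action on $\mathfrak E$ is conjugation by $\chi$.

We claim that $\chi$ has finite image contained in $\mathfrak E^\times$. Choose a point $b\in X(K)=\cX(W)$. Every Mumford cover splits over $b$, so $\chi$ is the Galois action on $V_\ell(A_b)$. By the semistable reduction theorem, an open subgroup of $G_K$ acts unipotently. An open subgroup also fixes $\mathfrak E$, so it acts by central, hence semisimple, elements. Thus $\chi$ has finite image.

By \cite{ST}, $A_b$ has potentially good reduction $A_0$, and each $\chi(\tau)$ is induced by an automorphism of $A_0$. Now $\mathfrak E$ is a rational subspace of $\End(A_0)\otimes\Q$, and $\End(A_0)\otimes\Q_\ell$ acts faithfully on the Tate module. Hence
\[
\chi(\tau)\in(\End(A_0)\otimes\Q)\cap(\mathfrak E\otimes\Q_\ell)=\mathfrak E,
\]
as claimed.

The map $\tau\mapsto\chi(\tau)^{-1}$ is a cocycle with values in $\mathfrak E^\times$. Galois descent is effective for abelian varieties up to isogeny \cite[Theorem 8.2]{Ri}. So we can twist $A$ by this cocycle and obtain an abelian variety $A'$ over $K(X)$. It is isogenous to $A$ over $\Kb(X)$, and the Galois action on $V_\ell A'$ factors through $\widehat\Gamma=\pi_1(\cX)$.

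By the N\'eron--Ogg--Shafarevich criterion, $A'$ extends to an abelian scheme over the complement of finitely many closed points of $\cX$. At these points $p\notin\mathfrak m^3$. Vasiu and Zink \cite[Corollary 4]{VaZ} prove that an abelian scheme over the punctured spectrum of a regular local ring of dimension at least $2$ and mixed characteristic extends if $p\notin\mathfrak m^p$. Hence $A'$ extends to $\cX$.
\end{proof}

\subsection{Equations of geometric origin}

\begin{prop}\label{dc}
If $V_\Gamma$ is of geometric origin, then $X_{\Kb}$ carries a non-isotrivial abelian scheme whose $\ell$-adic Tate modules are of Schottky type for all $\ell\neq p$.
\end{prop}

\begin{proof}
\emph{Step 1: the abelian scheme.} In the cohomology of the given family, take an irreducible rational local system $\VV$ whose complexification contains the monodromy of $V_\Gamma$. Its constituents are the Galois conjugates of this representation. They have trivial local monodromy, so they extend to $X$ together with their variations of Hodge structures. They are irreducible of rank $2$, so each has one Hodge type or two adjacent ones. Lemma \ref{hodge} gives a normalised, non-isotrivial abelian scheme $A$ with $H^1(A,\Q)=\VV\otimes\Q(i)$.

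Each constituent takes values in $\mathrm{SU}(2)$ or $\mathrm{SU}(1,1)$, so the trace field $F$ is totally real. Put $E=F(i)$. The algebra $R=\End(\VV)\otimes\Q(i)$ is central simple over $E$, of degree $e=1$ or $2$. It acts on $A$ up to isogeny, and $\dim A=e[E:\Q]$. For a suitable embedding $\iota:E\to\Kb$, the $\iota$-eigenspace of $H^1_{\rm dR}(A)$ is $V_\Gamma^{\,e}$.

By Gabber's lemma \cite{De2} and semistable reduction, there are a finite extension $L$ of $K$, a finite Galois cover $Z\to X_L$, possibly ramified, and an equivariant semistable model $\cZ$ of $Z$ over which $A$ extends to a semi-abelian scheme. We are free to enlarge $L$ and to refine $\cZ$.

\smallskip
\emph{Step 2: constancy in characteristic $p$.} Let $\cU$ be a connected, smooth, affine formal open subscheme of $\cZ$ over which $A$ is an abelian scheme. Let $U_0$ be its special fibre. We claim that $A|_{U_0}$ is isogenous to a constant abelian scheme $A_c\times U_0$.

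The generic fibre $\cU_L$ is contractible, so its map to $X$ lifts to $\Omega_\Gamma$. Thus $V_\Gamma$ has a horizontal basis on $\cU_L$. The bundle $H^1_{\rm dR}(A/\cU_L)$ is the realisation of the convergent isocrystal of $A|_{U_0}$ \cite{Og}. So the $\iota$-part of this isocrystal is trivial.

Descend $A|_{U_0}$ and its $E$-action to a finite field $\mathbb F_q$ over which $U_0$ has a point, and let $A_c$ be the fibre at this point. The $q$-Frobenius acts by an $L$-linear operator $\Phi$ on the horizontal sections of the $\iota$-part. At any point of $U_0(\mathbb F_{q^n})$, Frobenius acts on the $\iota$-part of the fibre as $\Phi^n$. Its characteristic polynomial over $E$ therefore depends only on $n$. Hence $A|_{U_0}$ and $A_c\times U_0$ have the same Frobenius traces. The claim follows from the Chebotarev theorem and Zarhin's semisimplicity and isogeny theorems \cite{Za}.

\smallskip
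\emph{Step 3: there is no degeneration.} Consider the generic point of a component of the special fibre of $\cZ$. The rational character group of the toric part of $A$ at this point is a module over $R$. A non-zero $R$-module has dimension at least $e[E:\Q]=\dim A$. So the fibre is an abelian variety or a torus.

In the first case, Step 2 shows that $A$ has good reduction along the whole component. In the second case $A$ is a torus along the whole component, and its Hodge bundle has degree $0$ there. By connectedness, the same case occurs on all components. Since $A$ is non-isotrivial, it is the first one. So $A$ is an abelian scheme over $\cZ$.

\smallskip
\emph{Step 4: the monodromy.} Let $\zeta$ be a point of type $2$ of $Z_{\CC_p}$, and let $D$ be its stabiliser in the Galois group of $Z\to X_L$. After refining $\cZ$, we find a $D$-stable $\cU$ as in Step 2 whose Shilov point is $\zeta$. An element $\gamma\in D$ acts on $A|_{\cU}$, compatibly with its action on $\cU$. Homomorphisms between constant abelian schemes are constant. So $\gamma$ acts on the factor $A_c$ by an element $\rho(\gamma)\in\End(A_c)\otimes\Q$ which commutes with $E$.

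Since $\gamma$ fixes $\zeta$, it preserves the lift $\cU_L\to\Omega_\Gamma$, and hence it fixes the horizontal sections of $V_\Gamma$. So $\rho(\gamma)$ is the identity on the $\iota$-part of $H^1_{\rm cris}(A_c)\otimes L$. Every non-zero abelian variety with an action of $E$ has non-zero $\iota$-part. Applying this to the image of $\rho(\gamma)-1$ gives $\rho(\gamma)=1$.

Thus $A[\ell^n]$ is constant over $\cU_L$, and $D$ fixes all its sections. The finite \'etale cover $A[\ell^n]\to X_{\CC_p}$ therefore splits completely above every point of type $2$. Choose compatible skeleta for this cover \cite{ABBR}. The complementary discs and annuli are then mapped with degree $1$, so the cover is a topological covering. Hence its components are Mumford covers.
\end{proof}

\subsection{The main theorem}

\begin{teo}\label{main}
Let $p$ be odd and let $\Gamma\subseteq\PGL_2(K)$ be a Schottky group of rank at least $2$ satisfying \emph{(V)}, for instance one contained in $\PGL_2(\Q_p)$. The following conditions are equivalent.
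\begin{enumerate}[$(a)$]
\item The group $\Gamma$ is arithmetic.
\item The model $\cX$ carries a non-isotrivial abelian scheme.
\item The curve $X_{\Kb}$ carries a non-isotrivial abelian scheme whose $\ell$-adic Tate module is of Schottky type for some $\ell\neq p$.
\item The equation $V_\Gamma$ is of geometric origin.
\end{enumerate}
\end{teo}

\begin{proof}
Proposition \ref{dc}, Proposition \ref{cb} and Theorem \ref{ba} give $(d)\Rightarrow(c)\Rightarrow(b)\Rightarrow(a)$. The implication $(a)\Rightarrow(d)$ is known (cf.\ \cite{Ih}, \cite{An}), and we recall the argument.

Let $F$, $\fp$ and $\overline B$ be as in Definition \ref{arith}. The inclusion $F\subseteq\Q_p\subseteq\Kb\simeq\CC$ defines a real place. Let $B$ be obtained from $\overline B$ by interchanging the invariants at this place and at $\fp$. By Theorem \ref{CD}, the curves $X$ and $S_U$ have a common Mumford cover. So it is enough to treat $S_U$.

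The curves $S_U$ carry a Schottky and a Fuchsian projective structure. Both are preserved by the morphisms in Theorem \ref{CD} $(ii)$. Their difference is therefore a holomorphic quadratic differential on $\mathfrak h$ which is invariant under a dense subgroup of $\mathrm{PSL}_2(\R)$, and so it is zero. Hence the complex monodromy of $V_{\Delta_U}$ is a lift of the Fuchsian representation.

A subgroup of finite index of $G_U$ lifts to the norm one units of $\cO_B$, and it acts on $\cO_B$ by left multiplication. The complex constituents of this representation are unitary or lifts of the Fuchsian one. Lemma \ref{hodge} $(ii)$, whose proof applies to any compact Riemann surface, realises them in an abelian scheme. So $V_{\Delta_U}$ is of geometric origin on a finite \'etale cover, and hence on $S_U$.
\end{proof}

\section{Examples: curves of small genus}\label{S5}

In small genus, hypothesis (V) holds for every Schottky group in $\PGL_2(K)$.

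\begin{cor}\label{genus}
Let $X$ be a Mumford curve over $K$ of genus $g\geq2$ which satisfies one of the conditions $(b)$, $(c)$, $(d)$. Then $g\geq(p+1)/2$. If $g=(p+1)/2$, then $\Gamma$ is arithmetic and, after conjugation, it acts simply transitively on the vertices of the Bruhat--Tits tree of $\PGL_2(\Q_p)$.
\end{cor}

\begin{proof}
Suppose that $g\leq(p+1)/2$. All terms in \eqref{euler} are non-negative, so $r_C\leq2g\leq p+1$ and (V) holds. By Theorem \ref{main}, $\Gamma$ is arithmetic and $\cT_\Gamma$ is $(p+1)$-regular. If there are $h$ orbits of vertices, \eqref{euler} reads $2g-2=(p-1)h$. Hence $h=1$ and $g=(p+1)/2$.
\end{proof}

\begin{example}
The Schottky groups of rank $(p+1)/2$ constructed in \cite[Ch.~IX]{GvdP} and \cite{AM} are arithmetic, so their curves satisfy $(b)$. They attain the bound of Corollary \ref{genus}. In particular, the bound is sharp for every prime $p\equiv1\bmod4$.
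\end{example}

\begin{example}
For $p\geq23$ the modular curve $X_0(p)$ is a Mumford curve over $K$ of genus $g$ with $2\leq g\leq(p+1)/12$. By Corollary \ref{genus}, the differential equation of its $p$-adic Schottky uniformisation is not of geometric origin.
\end{example}

\begin{remark}
Some restriction on the group is necessary. For $p\leq5$, the non-arithmetic triangle groups of \cite{Ka} are defined over extensions of $\Q_p$, and their Schottky subgroups of finite index have uniformising equations of geometric origin. We do not treat $p=2$, where the divided powers used in Lemma \ref{taylor} are not compatible with those of $W$. We also do not know whether geometric origin can be replaced by global nilpotence in Theorem \ref{main}.
\end{remark}

\end{document}
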